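\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand\Z{{\mathbb Z}}
\newcommand\Chat{{\hat{\mathbb C}}}
\newcommand\E{{\mathbf E}}
\newcommand\Prob{{\mathbf P}}
\newcommand\sm\smallsetminus
\newcommand\ol\overline
\newcommand\p\partial
\newcommand\SLE{SLE$_{8/3}$}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}

\title{Locally weighted self-avoiding polygons\\and the \SLE\ loop measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Critical self-avoiding polygons in the plane are conjectured to converge
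to the \SLE\ loop measure, independently of the short-range details of the
model. We show that this measure is stable: after a small symmetric local
reweighting, and the tuning of one parameter, its scaling limit is
unchanged. We then construct finite-range weights on self-avoiding polygons
in $\Z^2$ whose critical measures converge to the \SLE\ loop measure. The
convergence persists when the nonzero weights are perturbed.
\end{abstract}

\section{Introduction}

Lawler, Schramm and Werner conjectured in~\cite{LSWsaw} that the scaling
limit of the planar self-avoiding walk is the Schramm--Loewner evolution
with parameter $8/3$. The statement is simplest for closed walks.
Werner~\cite{Wloop} showed that, up to a constant, there is exactly one
nontrivial measure $\mu$ on simple loops that satisfies conformal
restriction. It is the measure on outer boundaries of Brownian loops, and it
is also called the \emph{\SLE\ loop measure}. If each self-avoiding polygon
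$\omega$ in $\Z^2$ receives mass $x^{|\omega|}$, where $|\omega|$ is its
length and $x$ is critical, then the scaling limit should be a multiple of
$\mu$. By universality, the same should hold when the mass includes a
short-range interaction that does not collapse the polygon.

Field and Lawler~\cite{FL} treat SLE as a measure whose total mass is a
partition function, in the expectation that discrete partition functions
converge to it. For the self-avoiding walk, the progress towards this has
come from exactly solvable structure. On the honeycomb lattice the critical
$x$ was found in~\cite{DCS}, and a proof of the size exponent $3/4$ is given
in the preprint~\cite{OAsaw}. On random quadrangulations, convergence to
\SLE\ was proved in~\cite{GM}. We know of no earlier proof of convergence to
\SLE\ for a self-avoiding walk or polygon with finite-range weights on a
fixed lattice. We give such a proof here.

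A \emph{loop} will mean a simple closed curve, regarded as a set. For a round
annulus $\mathcal A$, let $\mathcal U_{\mathcal A}$ be the set of loops in
$\mathcal A$ that surround its hole. We say that a measure $\nu$ on loops has
\emph{scaling limit} $c\mu$ if, for every $\mathcal A$, the image of $\nu$
under $\gamma\mapsto\delta\gamma$, restricted to $\mathcal U_{\mathcal A}$,
converges weakly as $\delta\downarrow0$ to the restriction of $c\mu$. The
topology is that of Hausdorff distance. The measures are not normalized, so
this includes convergence of partition functions.

A \emph{local weight} of range $R$ is a function $w\ge0$ on sets of edges of
$\Z^2\cap[-R,R]^2$ that is invariant under the symmetries of the square. It
defines the measures on self-avoiding polygons
\[
\nu_{w,x}(\omega)=x^{|\omega|}\prod_{v\in\omega\cap\Z^2}
 w\bigl((\omega-v)\cap[-R,R]^2\bigr),\qquad x>0.
\]

\begin{theorem}\label{lattice}
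There exist $R<\infty$, a local weight $w_0$ of range $R$, and
$\epsilon,c>0$ with the following property. For every local weight $w$ of
range $R$ with $(1-\epsilon)w_0\le w\le(1+\epsilon)w_0$, there is an $x$ such
that $\nu_{w,x}$ has scaling limit $c\mu$.
\end{theorem}

This $x$ is the critical value: for any larger or smaller one, the mass of
$\mathcal U_{\mathcal A}$ tends to infinity or to zero. The weight $w_0$ is
constructed for the purpose. Its range is not explicit, and it forbids many
local patterns. The case $w\equiv1$ remains open, and we do not treat walks
with endpoints.

The reason behind Theorem~\ref{lattice} is that $\mu$ is a stable fixed point
of the renormalization group. Let $n(\gamma)$ be the number of unit squares
centered at points of $\Z^2$ that $\gamma$ meets.

\begin{theorem}\label{stable}
For each $R\ge1$ there is an $\epsilon>0$ such that the following holds. Let
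$v(\gamma)$ be a Borel function of $\gamma\cap\{|z|<R\}$ that vanishes when
this set is empty, is invariant under rotation by $\pi/2$, and satisfies
$|v|\le\epsilon$. Then for some real $\beta$, the measure
\[
\exp\Bigl\{\beta\,n(\gamma)+\sum_{z\in\Z^2}v(\gamma-z)\Bigr\}\,\mu(d\gamma)
\]
has scaling limit $\mu$.
\end{theorem}

The number of nonzero terms in the sum diverges in the scaling limit. Results
of this type are known for perturbations of the Ising
model~\cite{GGM,OAising}, which has a free-fermion description. Our proof
uses the polymer form of the renormalization group, due to Brydges and
Yau~\cite{BY,Bry}, and has two new ingredients. The first is a norm on local
functions of a loop, defined by Brownian paths. It is exactly
submultiplicative, so regions crowded with many strands need no separate
treatment. The second is an expansion of the expectation of a symmetric local
function, with error of order $t^{-7/3}$ in a domain of size $t$. To obtain
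it we follow the idea of~\cite{FL} and express the law of the curve near an
interior point through an annulus partition function. That close encounters
of two strands are irrelevant, with exponent $35/12$, was predicted by
Saleur~\cite{Sal}.

Sect.~\ref{sec:prelim} collects facts about \SLE\ and introduces the norm. In
Sect.~\ref{sec:lattice} we state a general form of Theorem~\ref{stable} and
deduce Theorem~\ref{lattice} from it. The general form is proved in
Sect.~\ref{sec:rg}, and the expansion in Sect.~\ref{sec:est}.

\section{Preliminary results}\label{sec:prelim}

We write $B(z,r)$ for an open disk, $B_r=B(0,r)$, and $h=5/8$. Constants
$c,C$ may change from line to line, and are universal unless stated otherwise.
A function of a loop is \emph{local in} an open set $V$ if it is a Borel
function of $\gamma\cap V$ that vanishes when $\gamma\cap V=\emptyset$. It is
\emph{symmetric} if it is invariant under rotation by $\pi/2$.

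\subsection{\SLE\ and Brownian motion}\label{sec:facts}

An \emph{end} of a finitely connected domain $G$ is a prime end together with
a local conformal chart. If $G$ is simply connected with ends $a,b$, then
$\mu_G(a,b)$ is the law of chordal \SLE\ multiplied by $H_G(a,b)^h$, where
$H_G$ is the boundary Poisson kernel in the two charts. For general $G$, it
is the measure that agrees with these on curves lying in simply connected
subdomains~\cite{LSWrest,Law}. These measures are finite, conformally
covariant and reversible~\cite{Law,Zrev}, and they are consistent under
restriction. The Markov property takes the following form
(\cite[(1.2)]{FL}, with central charge zero). If the curve is cut at a
stopping time into $\gamma'$ and $\gamma''$, then
\begin{equation}\label{markov}
\mu_G(a,b)(d\gamma'd\gamma'')=k_a(d\gamma')\,1\{\gamma'\subset G\}\,
\mu_{G\sm\gamma'}(\mathrm{tip},b)(d\gamma''),
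\end{equation}
where $k_a$ depends on the charts at $a$ and at the tip, but not otherwise on
$G$ or $b$.

The letter $D$ denotes a bounded simply connected domain with locally
connected boundary and two ends $a,b$. We write $\Prob_D,\E_D$ for the law of
chordal \SLE\ in $D$. A chord of $D$ can be closed up into a loop without
changing it on a given closed disk in $D$, so local functions apply to chords
too. We use four further facts.
\begin{enumerate}
\item[(F1)] If $B_t\subset D$, then
$\Prob_D\{\gamma\cap\ol B_r\ne\emptyset\}\le C(r/t)^{2/3}$. If $D=B_t$,
$b=-a$ and $r\le t$, the reverse inequality holds with another
constant~\cite{Bef}.
\item[(F2)] Let $I$ be either arc of $\p D$ between $a$ and $b$. Take a
Poisson cloud, of suitable intensity, of Brownian excursions in $D$ with both
endpoints on $I$. The boundary of the cloud, seen from the other arc, has
law $\Prob_D$~\cite[Sect.~4.3]{Wcrr}.
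\item[(F3)] On loops surrounding $z$, the measure $\mu$ is a constant times
the outer boundary of the measure on Brownian loops rooted at $z$. The rooted
loops that leave $B(z,r)$ but not $B(z,R)$ have mass
$\log(R/r)$~\cite[Sects.~3--4]{Wloop}.
\item[(F4)] Orient a $\mu$-loop at random and root it according to its
Minkowski content. Explore it from the root up to a nontrivial stopping time.
The remainder is chordal \SLE\ in the complement~\cite{Zloop}. By
reversibility, one may then also explore backwards.
\end{enumerate}

\subsection{Factorization at a strand}

Fix a closed disk $Q$ and a smaller concentric closed disk, its \emph{core}.
A \emph{strand} of a curve is a component of its intersection with $Q$ that
is an arc, meets the core, and contains no endpoint of the curve. At the
endpoints $\eta^-,\eta^+$ of an oriented strand $\eta$, we use the chart given
by the map $z+O(1)$ of $\Chat\sm\eta$ onto the exterior of a disk.

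\begin{lemma}\label{factor}
There is a $\sigma$-finite measure $\lambda$ on oriented strands, invariant
under reversal and under rotations of $Q$, with the following property. For
all $G,a,b$, the measure $\mu_G(a,b)$, summed over the decompositions
$\gamma=\gamma_1\oplus\eta\oplus\gamma_2$ in which $\eta$ is a strand, equals
\[
\lambda(d\eta)\,\mu_{G\sm\eta}(a,\eta^-)(d\gamma_1)\,
\mu_{G\sm\eta}(\eta^+,b)(d\gamma_2)\,
1\{\eta\subset G,\ \gamma_1\cap\gamma_2=\emptyset\}.
\]
\end{lemma}

\begin{proof}
Call the summed measure $M$. Let $M'(d\gamma_1'd\eta\,d\gamma_2')$ be its
analogue in a disk $G'\supset Q$ with ends $a',b'$. Let $P\subset G\cap G'$ be
a small closed disk, and let $\tilde\gamma$ be a further arm, from a fixed
point of $\p P$ to $\eta^-$. Each of the pairs
\[
(\gamma_1,\gamma_2),\qquad(\tilde\gamma,\gamma_2),\qquad
(\tilde\gamma,\gamma_2'),\qquad(\gamma_1',\gamma_2')
\]
defines a measure on $\eta$ and all five arms. Namely, sample $\eta$ and the
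pair from the summed measure in $G$, $G\sm P$, $G'\sm P$ or $G'$
respectively. Then sample each other arm from its own \SLE\ measure in the
complement of $\eta$.

Consider the set where all four pairs are disjoint,
$\eta\cup\tilde\gamma\subset G\cap G'$, and $P$ misses
$\eta\cup\gamma_2\cup\gamma_2'$. The successive strands end at stopping times,
and consecutive pairs differ in one arm. Hence~\eqref{markov} and its reversal
show that the four measures agree on this set.

Given $\eta,\gamma_2,\gamma_2'$, some rational disk $P$ near $\eta^-$ gives
the permitted arms $\tilde\gamma$ positive, finite mass. We may therefore
integrate out $\tilde\gamma$ and cancel that mass. Integrating out
$\gamma_1',\gamma_2'$ now gives the lemma, with $\lambda(d\eta)$ equal to
$M'(d\eta)$ divided by the mass of disjoint pairs $(\gamma_1',\gamma_2')$. The
formula determines $\lambda$, which implies its invariance.
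\end{proof}

Now take a periodic array of disjoint translates of $Q$. The arcs between
consecutive strands of a loop are its \emph{links}. Write
$\mu(\eta,\tilde\eta)$ for the \SLE\ measure from $\eta^+$ to $\tilde\eta^-$
in $\Chat\sm(\eta\cup\tilde\eta)$.

\begin{corollary}\label{chain}
On oriented loops with $n\ge3$ strands, one of them marked as the first, the
measure $\mu$ is
\[
c\prod_{j\in\Z/n\Z}\lambda(d\eta_j)\,\mu(\eta_j,\eta_{j+1})(d\gamma_j),
\]
restricted to simple concatenations whose links $\gamma_j$ avoid all cores.
The constant $c$ does not depend on $n$.
\end{corollary}

\begin{proof}
Mark a strand and put the root in the interior of its core. By (F4), the
marked measure has the form
$\lambda'(d\eta)\,\mu_{\Chat\sm\eta}(\eta^+,\eta^-)$. Mark a second strand in
another disk, and apply Lemma~\ref{factor} in both orders. This gives
$\lambda'\otimes\lambda=\lambda\otimes\lambda'$, so $\lambda'=c\lambda$. Now
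apply the lemma repeatedly.
\end{proof}

\subsection{A Brownian norm}

Let $V,W$ be bounded domains with $\ol V\subset W$. A \emph{visit} is a path
from $\p V$ stopped on leaving $W$. A path that starts and ends outside $W$
makes finitely many successive visits, and they contain its trace in $V$.

\begin{definition}
A loop $\gamma$ is \emph{compatible} with a finite list $\xi$ of visits if
some component $\Omega\not\subset V$ of $\Chat\sm\gamma$ satisfies:
\begin{enumerate}
\item[(i)] the trace of $\xi$ contains $\gamma\cap V$ and misses
$\Omega\cap V$;
\item[(ii)] every path in $V$ with both endpoints in $\Omega$ has algebraic
intersection number zero with $\xi$.
\end{enumerate}
For $K$ local in $V$, let $K^*(\xi)$ be the supremum of $|K(\gamma)|$ over
compatible loops, or zero if there are none. This function is universally
measurable. Set
\[
\|K\|_{V,W}=\sup\E[K^*(\xi)].
\]
Here the visits are independent Brownian motions conditioned on their exit
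points, and the supremum is over their number and their endpoints.
\end{definition}

This is a seminorm, it is invariant under similarities, and it is at most
$\sup|K|$.

\begin{lemma}\label{product}
Let $K_1,\dots,K_n$ be local in $V_1,\dots,V_n$, where $n\ge1$ and the sets
$\ol W_j$ are disjoint. Put $K=\prod K_j$ and $k=\prod\|K_j\|_{V_j,W_j}$.
\begin{enumerate}
\item[(a)] If every $\ol W_j\subset V$, then $\|K\|_{V,W}\le k$.
\item[(b)] If the $\ol W_j$ lie in a closed disk in $D$, then $\E_D|K|\le k$.
\item[(c)] If every $\ol W_j\subset B(z,R)\sm\ol B(z,r)$, then the
$\mu$-integral of $|K|$ over the loops in $B(z,R)$ that surround $z$ is at
most $Ck\log(R/r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case there is a family of Brownian paths: the visits $\xi$, the cloud
of (F2), or the rooted loop of (F3). Its visits to the various $V_j$ are
conditionally independent, given their endpoints and the remainder of the
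paths. It is therefore enough that $\gamma$ be compatible with the visits to
each $V_j$. In (a), conditions (i) and (ii) pass from $V$ to $V_j$. In (b),
take the side of $\gamma$ away from $I$. A path in $D$ between two points of
that side can be deformed into it, which gives (ii). In (c), take the outside
of $\gamma$, where the Brownian loop has winding number zero.
\end{proof}

Let $I_{r,R}$ be the indicator that $\gamma$ contains four disjoint arcs
crossing the annulus $\{r\le|z|\le R\}$.

\begin{lemma}\label{four}
If $V$ contains this annulus, then $\|I_{r,R}\|_{V,W}\le C(r/R)^{5/2}$.
\end{lemma}

\begin{proof}
A \emph{crossing} of an annulus by $\xi$ is a subarc that joins the two
boundary circles and otherwise lies between them. Call an annulus
\emph{split} if no crossing separates its two boundary circles, and there are
two pairs of crossings whose unions are disjoint.

Given their number $n$ and their endpoints, the crossings are independent
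Brownian excursions. Suppose that the ratio $S$ of the radii is at least
$16$. Each crossing then separates the circles with probability at least $c$.
Between its first hits of twice the inner and half the outer radius, an
outward crossing has density at most $C\log S$ with respect to Brownian
motion. Inward crossings are reversals of outward ones. The intersection
exponent for two pairs of Brownian motions is $35/12$~\cite{LSWexp}. So the
conditional probability of being split is at most
\[
n^4(1-c)^{n-4}S^{-35/12+o(1)}\le CS^{-14/5}.
\]
These bounds multiply over disjoint annuli.

Now let $\gamma$ be compatible with $\xi$, with $I_{r,R}(\gamma)=1$, and
shrink the annulus slightly. By following the first and third arcs closely on
the side of $\Omega$, we find two disjoint arcs in $\Omega$ across the
annulus. They cut it into two sectors, each containing an arc of $\gamma$.
Thus $\xi$ meets every concentric circle inside each sector, and it cannot
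pass through the sides of a sector.

By (ii), $\xi$ crosses a sector an even number of times. If this number is
zero, the arcs of $\xi$ attached to the inner circle reach some radius $s$,
and those attached to the outer circle reach every larger radius. In either
case the sector contains two crossings of every subannulus that avoids one
exceptional radius. Hence every subannulus avoiding two exceptional radii is
split. Sum over the $O(1+\log^2(R/r))$ dyadic positions of these radii.
\end{proof}

\begin{lemma}\label{dct}
Let $0\le\phi_k\le1$ be local in $B_1$. If $\phi_k(\gamma)\to0$ for every
loop that leaves $B_2$ and misses the origin, then
$\|\phi_k\|_{B_2,B_3}\to0$.
\end{lemma}

\begin{proof}
A compatible loop leaves $B_2$, because the visits do. Each visit has
probability at least $c$ of containing a circuit in $B_{3/2}$ around $B_1$,
and then no compatible loop meets $B_1$. So we may fix the number of visits.
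By Harnack's inequality, the law of their trace in $B_{3/2}$ is then dominated
by one finite measure, whatever the endpoints. Almost surely this trace misses
the origin.

The complement of the trace in $B_{3/2}$ has only finitely many components of
diameter at least $1/2$, by local connectivity. By (i), $\Omega\cap B_1$ is
the intersection of $B_1$ with a union of such components. There are thus
finitely many possibilities for $\gamma\cap B_1=\p\Omega\cap B_1$, and
dominated convergence applies.
\end{proof}

\section{Polygons on the square lattice}\label{sec:lattice}

In this section we deduce Theorems~\ref{lattice} and~\ref{stable} from
Theorem~\ref{general} below, whose proof occupies Sect.~\ref{sec:rg}.

\subsection{Perturbations}

We need to allow extra randomness, and factors that vanish on rare events.

\begin{definition}
A \emph{perturbation of range $R$} assigns to each loop $\gamma$ a family of
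random variables $g_z\ge0$, $z\in\Z^2$, covariantly under translations and
under rotation by $\pi/2$. We require that $g_z=1$ if $\gamma$ misses
$B(z,R)$, that the law of $(g_z)_{z\in S}$ depend only on
$\gamma\cap(S+B_R)$, and that families indexed by sets more than $2R$ apart be
independent. The perturbation has \emph{size} $\epsilon$ if
\[
g_0\le1+\epsilon\quad\text{and}\quad
\bigl\|\,\E|g_0-1|\,\bigr\|_{B_{2R},B_{3R}}\le\epsilon,
\]
where $\E$ averages over the extra randomness.
\end{definition}

\begin{theorem}\label{general}
For each $R\ge1$ there are $\epsilon,\beta_0>0$ such that the following holds.
Let $\chi$ be symmetric and local in $B_R$, with
$1\{\gamma\cap B_{1/4}\ne\emptyset\}\le\chi\le1$. Let $g^\beta$,
$|\beta|\le\beta_0$, be perturbations of range $R$ and size $\epsilon$ that
are continuous in $\beta$ for the supremum norm. Then for some $\beta$, the
measure $F\mu$ has scaling limit $\mu$, where
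\[
F(\gamma)=\E\prod_{z\in\Z^2}g_z^\beta\,e^{\beta\chi(\gamma-z)}.
\]
\end{theorem}

Theorem~\ref{stable} is the case $g_z=e^{v(\gamma-z)}$. For the rest of this
section we take $R=20$. A \emph{box} is a unit square centered at a point
of~$\Z^2$.

\subsection{Reduction to finitely many pieces}\label{sec:labels}

Let $M$ be odd and $\tau>0$ rational. At each point of $M^{-1}\Z^2$, place a
disk of radius $(\frac12-\tau)/M$ with core of radius $(\frac12-2\tau)/M$. An
arc is \emph{long} if it avoids the cores and has diameter at least $1/100$.

\begin{lemma}\label{long}
If $\tau$ is small, then the indicator that $\gamma\cap B_{19}$ contains a
long arc tends to zero in $\|\cdot\|_{B_{40},B_{60}}$ as $M\to\infty$.
\end{lemma}

\begin{proof}
A long arc passes within $2\tau/M$ of the midpoints of a chain of
$k=\lfloor cM\rfloor$ distinct edges of $M^{-1}\Z^2$, consecutive ones lying
on a common face. There are at most $CM^26^k$ such chains. By Lemma~\ref{dct},
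we can choose $\tau$ so that each passage has norm at most $1/12$ in
concentric disks of radii $0.2/M$ and $0.3/M$. Apply Lemma~\ref{product}(a).
\end{proof}

Consider the space of oriented arcs that lie in one of the disks, meet its
core and end on its boundary. Consider also the space of oriented arcs of
diameter less than $1/100$ that avoid the cores. Give both spaces the uniform
metric, modulo reparametrization. Let $\Gamma_0$ be generated by the
translations of $\Z^2$ and rotation by $\pi/2$, and let $\Gamma$ be generated
by $\Gamma_0$ and reversal.

Choose countable, locally finite, continuous partitions of unity $(\phi_i)$
on the first space and $(\phi_\sigma)$ on the second. Let their supports
$\{\phi>0\}$ have diameters at most $\epsilon_2$ and
$\epsilon_1\ge\epsilon_2$ respectively. We can make them $\Gamma$-covariant,
with $\Gamma$ acting freely on the indices. To do so, start from a
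translation-covariant partition and use its eight rotated and reversed copies,
each divided by eight. We \emph{retain} finitely many orbits of indices.

Call the strands and links of a loop its \emph{pieces}. Label the pieces
independently, with probabilities given by the partitions. Long links get no
label, and reversing a piece reverses its label. Two labels are
\emph{separated} if no arc in the support of one meets an arc in the support
of the other. A labelled loop is \emph{admissible} if it has at least three
strands, every piece has a retained label, and non-adjacent pieces have
separated labels. For separated $i,i'$, put
\[
N_\sigma(\eta,\eta')=\int\phi_\sigma\,d\mu(\eta,\eta'),\qquad
N(i,\sigma,i')=\inf_{\phi_i(\eta)\phi_{i'}(\eta')>0}N_\sigma(\eta,\eta').
\]

\begin{lemma}\label{lsc}
The function $N_\sigma$ is lower semicontinuous on pairs of disjoint strands.
\end{lemma}

\begin{proof}
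Arcs that converge uniformly to a simple arc are uniformly locally connected.
Hence the conformal maps from round annuli onto $\Chat\sm(\eta\cup\eta')$
converge uniformly up to the boundary (see~\cite[Chapter~2]{Pom}). The moduli
and marked points converge, and by Schwarz reflection so do the derivatives in
the charts. The measure in a round annulus is a sum, over lifts of the
endpoint, of the measures in the covering strip, restricted to the open set of
curves that miss their translates. The strip measures depend weakly
continuously on the parameters. The portmanteau theorem gives the result.
\end{proof}

Attach to each link the \emph{ratio}
$N(i,\sigma,i')/N_\sigma(\eta,\eta')\le1$, where $\eta,\eta'$ are the adjacent
strands. We read $0/0$ as $1$; this case has measure zero. Set $g_z=0$ if
$\gamma\cap B(z,19)$ contains a long arc, or if admissibility fails at a piece
that meets $B(z,15)$. Otherwise let $g_z$ be the product, over the strands in
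the box at $z$, of the square roots of the ratios of their two links. This is
a perturbation of range~$20$.

Its size can be made as small as we wish. First choose $M$ by
Lemma~\ref{long}. Then, in this order, take $\epsilon_1$ small, retain many
link labels, take $\epsilon_2$ small, and retain many strand labels. Each step
is justified by Lemma~\ref{dct}. Indeed, a fixed loop has finitely many
pieces, non-adjacent ones are a positive distance apart, and its ratios tend
to $1$ as $\epsilon_2\to0$ by Lemma~\ref{lsc}. Fix all these choices so that
the size is at most $\epsilon/2$.

Now weight the labelled $\mu$-loops by $\prod g_z$ and apply
Corollary~\ref{chain}. Separation makes the simplicity constraint automatic.
Integrating first over the links, we see that an admissible cycle of labels
has mass exactly
\begin{equation}\label{cycle}
c\prod_j\Bigl(\int\phi_{i_j}\,d\lambda\Bigr)\,N(i_j,\sigma_j,i_{j+1}).
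\end{equation}
This mass is finite, because it comes from loops in a bounded set with
diameter bounded below. We discard all labels and triples that occur in no
cycle of positive mass.

\subsection{Proof of Theorem~\ref{lattice}}

For each strand label, choose a rectilinear arc with rational vertices in its
support. Such arcs are dense and the support is open. For each triple
$(i,\sigma,i')$, positivity of $N$ gives an arc in the support of
$\phi_\sigma$ that joins the two chosen strands and otherwise avoids them. We
may take it rectilinear and rational too. Make these choices
$\Gamma$-covariantly. There are finitely many orbits, so all the arcs lie on
one lattice $M_1^{-1}\Z^2$. An admissible cycle now gives a self-avoiding
polygon, within bounded uniform distance of the original loop.

We next write the labels into the polygon. Add to each strand label the number
$k$ of strands of the cycle in its box; separation bounds $k$. Number the
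$\Gamma_0$-orbits of unoriented augmented strand labels and triples by
$j=1,2,\dots$. Refine the lattice by a large factor $n$. Covariantly choose
one old edge on each arc, and put a \emph{comb} in its middle third. The comb
consists of $\lfloor n/10\rfloor$ teeth of width and spacing one, followed by
one tooth of width $j+1$, all on the same side. The teeth have height
$\lceil\sqrt n/k\rceil$ on a strand and height one on a link. Call the
resulting arcs \emph{tiles}.

For large $n$ the polygon is still self-avoiding, and short segments occur
only in combs. Each comb determines $j$ and the lattice symmetry that places
its tile. The strand tiles of any occupied box have total length $P+O(n)$,
where $P=n^{3/2}/5$, and each link tile has length $O(n)$. These constants
depend on the earlier choices but not on $n$.

Take all images of these polygons under the symmetry group of the refined
lattice. They fall into finitely many disjoint classes, one for each coset of
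$\Gamma_0$. Let the range of $w_0$ be three box lengths. Set $w_0=0$ on every
pattern that occurs around no vertex of such a polygon. On the other patterns,
let $w_0$ be the tile's factor in~\eqref{cycle} if the center is the first
vertex of a comb, and $1$ otherwise. Adjacency of tiles, separation and the
counts $k$ can all be checked within this range. So every polygon of positive
weight belongs to one of the classes, and its weight is a constant
times~\eqref{cycle}.

Finally, let $w$ be close to $w_0$ and put $x=e^{\beta/P}$. Let $\chi$ be the
indicator that $\gamma$ meets $B_{1/4}$ or a core in the box at $0$. On
admissible loops, $\chi$ is the indicator that this box is occupied. Assign
each strand tile to its box, and half of each link tile to the box at either
end. On the class of the identity coset, this gives
\[
\nu_{w,x}/\nu_{w_0,1}=\prod_z e^{\beta\chi(\gamma-z)}\,\theta_z^\beta,
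\]
where $\theta_z^\beta$ is a covariant function of the labels in $B(z,10)$. Set
$\theta_z^\beta=1$ when those labels do not define tiles. For
$|\beta|\le\beta_0$, this factor is uniformly close to $1$ if we first take
$n$ large and then $w/w_0$ close to $1$. Theorem~\ref{general} therefore
applies to $g_z\theta_z^\beta$, and this class has scaling limit $c\mu$ for
some $\beta$. The other classes are isometric images of it. \qed

\section{Renormalizing a perturbation}\label{sec:rg}

The aim of this section is to prove Theorem~\ref{general}. The main estimate
is the following; its proof is in Sect.~\ref{sec:est}. If $0\in D$, let $t$ be
the conformal radius of $D$ at $0$, and let $\alpha/\pi$ be the harmonic
measure from $0$ of an arc of $\p D$ between $a$ and $b$.

\begin{proposition}\label{estimate}
Let $J$ be symmetric and local in $B_1$, with
$\|J\|:=\|J\|_{B_1,B_2}<\infty$. There is a number $m(J)$, with
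$|m(J)|\le C\|J\|$, such that for all $D\supset B_3$ and all $a,b$,
\[
\bigl|\E_D[J]-m(J)\,t^{-2/3}\sin^2\alpha\bigr|\le C\|J\|\,t^{-7/3}.
\]
\end{proposition}

Thus $m(J)=\lim t^{2/3}\E_{B_t}[J]$, with antipodal ends. By scaling, this
defines a positive linear functional on symmetric functions local in any disk.

\subsection{Polymers}

Let $L$ be a large odd integer; constants $C$ do not depend on it. Fix an odd
$\ell\ge100R$. The \emph{blocks} of level $n$ are the closed squares of side
$\ell L^n$ centered on $\ell L^n\Z^2$. At each level we use this side as the
unit of length. A \emph{polymer} $X$ is a finite connected union of blocks,
where corners connect, and $|X|$ is its number of blocks. Let $V(X)$ and
$W(X)$ be its open neighborhoods of radii $1/10$ and $1/5$, and let
$\|\cdot\|_X$ be the corresponding norm.

An \emph{activity} $K$ assigns to each polymer a function $K(X)$ local in
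$V(X)$. Put
\[
\|K\|=\sup_B\sum_{X\supset B}L^{|X|}\|K(X)\|_X,\qquad
\mathcal Z(K)=\sum_{\{X_j\}}\prod_jK(X_j).
\]
The supremum is over blocks. The last sum is over finite families of disjoint
polymers, including the empty family. A polymer is \emph{small} if $|X|\le40$,
and we set
\[
J_B=\sum_{\text{small }X\supset B}K(X)/|X|.
\]
If $x$ is the center of $B$, then $J_B$ is local in $B(x,100)$. Its norm
$\|J_B\|$ for the pair $B(x,100),B(x,200)$ is at most $\|K\|/L$.

We regroup $\mathcal Z(K)$ at the next level, whose blocks we call \emph{big}.
As in~\cite{ABKM}, small polymers are assigned to single big blocks. Each
small $X$ gives one \emph{item} for each $B\subset X$. The item has activity
$K(X)/|X|$, and its \emph{shadow} is the big block containing $B$. Each other
$X$ gives one item, with activity $K(X)$, whose shadow $\ol X$ is the smallest
union of big blocks containing~$X$.

For a big polymer $U$, let $\hat K(U)$ be the sum of the products of
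activities, over families of items whose polymers are disjoint and whose
shadows have union $U$. For these items $\ol{W(X)}\subset V(U)$. So items
belonging to disjoint $U$ are automatically disjoint, and
$\mathcal Z(\hat K)=\mathcal Z(K)$. Write
\begin{equation}\label{split}
\hat K(U)=1\{|U|=1\}\sum_{B\subset U}J_B+K^{\mathrm{rem}}(U).
\end{equation}

\begin{lemma}\label{rem}
If $\|K\|\le L^{-4}$, then
$\|K^{\mathrm{rem}}\|\le L^{-18}\|K\|+L^8\|K\|^2$.
\end{lemma}

\begin{proof}
Cut a tour of a spanning tree of $X$ into stretches of $L$ blocks. This shows
that $|\ol X|\le4(2|X|/L+1)\le|X|/2$ if $X$ is not small. Such polymers, taken
singly, contribute at most $L^2L^{-20}\|K\|$.

Weight the norm of each item by $L^{2|\mathrm{shadow}|}$. The items whose
shadows contain a given big block then have total weight at most
$u=L^4\|K\|$. By Lemma~\ref{product}(a), the families of two or more items
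contribute to $\|K^{\mathrm{rem}}(U)\|_U$ at most
\[
L^{-2|U|}\sum_{k\ge2}(u|U|)^k/k!\le u^2L^{-2|U|}e^{|U|}.
\]
At most $C^k$ polymers of size $k$ contain a given block, so the lemma follows
for large $L$.
\end{proof}

\subsection{Resampling}

Let $A$ be a union of blocks of some higher level, possibly empty. It will be
an obstacle that the loop must avoid. Let $B$ be a block with center $x$, let
$\Delta=B(x,L/20)$, and let $\hat\Delta$ be the closed axis-parallel square
circumscribed about $\Delta$. Let $r_*$ be a large universal power of two.

For $J$ local in $B(x,100)$, we define $T_BJ$ as follows. It is zero if
$\gamma\subset\ol\Delta$ or if $\gamma$ meets $A\cap\hat\Delta$. Otherwise,
let $r$ be the largest power of two in $[r_*,L/80]$ such that at most one
component of $\gamma\cap\Delta$ meets $\ol B(x,r)$. If there is no such $r$,
or if $\gamma$ misses $B(x,r)$, put $T_BJ=J$. In the remaining case, delete
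the arc of that component between its first and last points $a,b$ in
$\ol B(x,r)$. Remove from $\Delta$ both $A$ and the rest of $\gamma$, let $D$
be the component that contains the deleted arc, and put $T_BJ=\E_D[J]$.

The domain $D$ is simply connected, since everything removed is connected to
$\p\Delta$. The function $T_BJ$ is local in $V(U)$, where $U$ is the big block
containing $B$.

\begin{lemma}\label{contract}
Let $s=\dist(x,A)$. If $s>1000$, assume that $J$ is symmetric about $x$, and
let $m$ be $m(J)$ computed with origin $x$. Otherwise let $m=0$. Then
\[
\|T_BJ\|_U\le C|m|+\frac{C\,L^{-4/3}}{1+\min(s,L)}\,\|J\|.
\]
Moreover, $T_BJ=0$ if $B(x,100)\subset A$.
\end{lemma}

\begin{proof}
The last statement is clear. We first show that for
$\max(s,1000)\le s'\le r$,
\begin{equation}\label{wedge}
\Prob_D\{\gamma\text{ meets }\ol B(x,s')\}\le C(s'/r)^{4/3}.
\end{equation}
The set $A\cap\hat\Delta$ is connected, so it lies on one side of the loop.
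Since $\p D\cap B(x,r)\subset A$, the arc $I$ of $\p D$ on the other side
misses $B(x,r)$. Use (F2) with this arc. The set $A$ contains a quarter disk
of radius $L/2$ with vertex at distance $s$ from $x$. An excursion from $I$
that meets $\ol B(x,s')$ must therefore cross an annular sector of angle
$3\pi/2$, once inwards and once outwards. Each crossing contributes a factor
$C(s'/r)^{2/3}$ to the mass of such excursions. This gives~\eqref{wedge}.

Next we claim that, with $\hat s=1+\min(s,r)$,
\begin{equation}\label{pointwise}
|\E_D[J]|\le C|m|+C\|J\|\,\hat s^{-7/3}(\hat s/r)^{4/3}.
\end{equation}
If $s\ge r$, then $D\supset B(x,r)$, and this is Proposition~\ref{estimate}.
If $1000<s<r$, then $B(x,s)$ lies in $D$ or is disjoint from it. Stop the
curve on reaching $\ol B(x,s/2)$, and combine~\eqref{wedge} with the
proposition.

If $s\le1000$, remove from $A$ the open square of side $1000$ centered at
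$x$. This replaces $D$ by a simply connected $\tilde D\supset D$, for
which~\eqref{wedge} holds by the same proof. For large $r_*$, the curve in
$\tilde D$ stays in $D$ with probability at least $1/2$. By restriction,
$\E_D|J|\le2\E_{\tilde D}|J|$. Stopping at $\ol B(x,300)$ and using
Lemma~\ref{product}(b) bounds this by $C\|J\|r^{-4/3}$. This
proves~\eqref{pointwise}.

If $r$ is not the largest permitted value, two components meet $\ol B(x,2r)$.
By Lemma~\ref{four}, the event that resampling occurs at radius $r$ therefore
has norm at most $C(r/L)^{5/2}$; for the largest value this bound is trivial.
The event that no $r$ exists contributes at most $CL^{-5/2}\|J\|$, by
Lemmas~\ref{four} and~\ref{product}(a). Multiply~\eqref{pointwise} by
$(r/L)^{5/2}$ and sum over $r$.
\end{proof}

Define the next activity $K'$ by replacing each $J_B$ in~\eqref{split} with
$T_BJ_B$. Suppose that $A=A_1\cup A_2$, where both parts are unions of blocks
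of the higher level, $A_1$ is nonempty and bounded, and $A_2$ has bounded
complement. Let $E=E(A_1,A_2)$ be the set of loops with $A_1$ inside and $A_2$
outside.

\begin{lemma}\label{invariant}
We have $\int_E\mathcal Z(K')\,d\mu=\int_E\mathcal Z(K)\,d\mu$, provided that
the expansions, with any of the replacements made, are absolutely integrable
on $E$. If $A=\emptyset$ and $t$ is large, then
$\E_{B_t}[T_BJ]=\E_{B_t}[J]$.
\end{lemma}

\begin{proof}
Expand $\mathcal Z(\hat K)$ and replace one factor $J_B$ at a time. The other
factors depend only on $\gamma\sm\ol\Delta$. A loop in $E$ leaves $\ol\Delta$,
so we may root it according to its normalized Minkowski content outside
$\ol\Delta$. Fix $r$, and explore in both directions until $\ol B(x,r)$ is
reached. By (F4) and restriction, the remaining arc, conditioned to lie in
$\Delta\sm A$, has law $\Prob_D$. Under this conditioning, the explored part
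determines whether $r$ is the resampling radius. It also determines whether
$E$ holds, because $D$ is simply connected and misses $A$. So $T_BJ_B$ is the
conditional expectation of $J_B$. The second statement is proved in the same
way.
\end{proof}

\subsection{Proof of Theorem~\ref{general}}

For a block $B$ of level $0$, let $f_B$ be the product of the factors
$g_z^\beta e^{\beta\chi(\gamma-z)}$ over the sites in $B$. Expanding
$\prod(1+(f_B-1))$ and using independence gives $F=\mathcal Z(K_0)$, where
\[
K_0(X)=\E\prod_{B\subset X}(f_B-1).
\]
Let $K_n$ be the iterates of $K\mapsto K'$ with $A=\emptyset$. They are
covariant under the translations and rotations of the block lattice. Let
$m_n=m(J_B)$ for the central block of level $n$, in the units of that level.

If $A$ is a union of blocks of level $N$, let $K_0^A(X)=K_0(X)$ when every
block of $X$ is within distance $1$ of the complement of $A$, and let it be
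zero otherwise. Then $F=\mathcal Z(K_0^A)$ on loops that avoid $A$. Let
$K_n^A$, $n\le N$, be the iterates with obstacle $A$. By induction,
$K_n^A(X)=K_n(X)$ if $V(X)$ misses $A$. Also $K_n^A(X)=0$ unless every block
of $X$ is within distance $1$ of the complement of $A$.

In a big block, at most $CL$ centers lie at a distance in $[k,k+1)$ from
$\p A$. So Lemmas~\ref{rem} and~\ref{contract} give, for $A$ empty or not,
\begin{equation}\label{flow1}
\|K_{n+1}^A\|\le CL^3|m_n|+CL^{-1/3}(\log L)\|K_n^A\|+L^8\|K_n^A\|^2.
\end{equation}
By Lemma~\ref{invariant} and Proposition~\ref{estimate}, each of the $L^2$
terms $T_BJ_B$ in the central big block has
$t^{2/3}\E_{B_t}[T_BJ_B]\to m_n$. The change of units contributes a factor
$L^{-2/3}$. Hence
\begin{equation}\label{flow2}
|m_{n+1}-L^{4/3}m_n|\le CL^{-18}\|K_n\|+CL^8\|K_n\|^2.
\end{equation}

\smallskip\noindent\emph{Initial values.}
Fix $L$ large depending on $\ell$, then $\rho_0$ small depending on $L$. Put
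$\rho_n=2^{-n}\rho_0$ and $\beta_0=L^{-2}\rho_0$. If $g\equiv1$, then
$|K_0(X)|\le(2\ell^2|\beta|)^{|X|}$. In this case $\|K_0\|\le\rho_0/2$ and
\[
m_0=\beta\,\ell^{4/3}m(\chi)+O_{L}(\beta^2),
\]
where $m(\chi)\ge c$ by (F1). So $\pm m_0\ge2L^{-4}\rho_0$ at
$\beta=\pm\beta_0$.

For general $g$ we have $|f_B-1|\le1$, and $X$ contains at least $|X|/4$
disjoint blocks. Lemma~\ref{product}(a) gives
\[
\|K_0(X)\|_X\le\bigl(C\ell^2(\epsilon+\beta_0)\bigr)^{|X|/4}.
\]
Also $K_0(X)$ differs from its value for $g\equiv1$ by at most
$C\ell^2|X|\epsilon$ in norm. By dominated convergence we can choose
$\epsilon$ so that $\|K_0\|\le\rho_0$ for all $\beta$, and
$\pm m_0\ge L^{-4}\rho_0$ at $\pm\beta_0$. The same bounds show that $K_0$ is
continuous in $\beta$.

\smallskip\noindent\emph{Choice of $\beta$.}
We construct nested closed intervals of values of $\beta$. On the $n$th we
require
\[
\|K_n\|\le\rho_n,\qquad|m_n|\le L^{-4}\rho_n,
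\]
with $m_n$ taking its two extreme values at the endpoints. The interval for
$n=0$ exists by the intermediate value theorem. On the $n$th
interval,~\eqref{flow1} gives $\|K_{n+1}\|\le\rho_{n+1}$. By~\eqref{flow2},
$m_{n+1}$ lies beyond $\pm L^{-4}\rho_{n+1}$ at the two endpoints. It is
continuous in $\beta$, since $K'$ is a convergent power series in $K$. So the
next interval exists. Take $\beta$ in all of them. Then~\eqref{flow1} also
gives $\|K_n^A\|\le\rho_n$ for every obstacle $A$ of level $N\ge n$.

\smallskip\noindent\emph{Convergence.}
Fix $\mathcal A=\{r_1<|z-z_0|<r_2\}$ and $0<\zeta<r_1/100$. Given $\delta$,
choose $N$ with $\zeta/L<\delta\ell L^N\le\zeta$, and scale the plane by
$\delta$. A \emph{grid event} is an event $E(A_1,A_2)$ of level $N$ with
$A_1\supset B(z_0,r_1/2)$ and $A_2\supset\{|z-z_0|\ge2r_2\}$.

For such an obstacle, only finitely many polymers of each level have nonzero
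activity, and their sets $W(X)$ stay in a fixed annulus about $z_0$.
Lemma~\ref{product}(c) thus supplies the integrability needed in
Lemma~\ref{invariant}. At level $N$ the number of blocks involved is bounded
independently of $\delta$. Therefore
\[
\Bigl|\int_EF\,d\mu-\mu(E)\Bigr|
=\Bigl|\int_E\bigl(\mathcal Z(K_N^A)-1\bigr)\,d\mu\Bigr|
\le C(\mathcal A,\zeta,L)\,\rho_N,
\]
which tends to zero with $\delta$. Grid events are closed under intersection
and their number is bounded, so the same holds for their unions.

Let $O\subset\mathcal U_{\mathcal A}$ be open. By the Jordan curve theorem,
each loop of $O$ lies in a grid event contained in $O$, for every sufficiently
fine grid. Letting $\delta\to0$ and then $\zeta\to0$ gives
$\liminf\int_OF\,d\mu\ge\mu(O)$. On the other hand, $\mathcal U_{\mathcal A}$
is contained in a grid event, which lies in $\mathcal U_{\mathcal A'}$ for a
slightly larger annulus $\mathcal A'$. By scale invariance of $\mu$, we have
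$\mu(\mathcal U_{\mathcal A'})\downarrow\mu(\mathcal U_{\mathcal A})$ as
$\mathcal A'$ shrinks. So the total masses converge too, and weak convergence
follows. \qed

\subsection{Estimate on the expectation of a local function}\label{sec:est}

It remains to prove Proposition~\ref{estimate}. Consider the cylinder of
circumference $2\pi$ and height $p$, and put $q=e^{-p}$. Mark $x_1,x_2$ on the
bottom and $y_1+ip,y_2+ip$ on the top. Let $Z$ be the mass of pairs of
disjoint \SLE\ curves from the bottom points to the top points, summed over
both pairings. Write
\[
\alpha=\frac{x_2-x_1}2,\qquad\alpha'=\frac{y_2-y_1}2,\qquad
\psi=\frac{x_1+x_2-y_1-y_2}2,
\]
with $\alpha,\alpha'\in(0,\pi)$, and put
\[
Y=\sum_{j,k}\cos(x_j-y_k)=4\cos\alpha\cos\alpha'\cos\psi.
\]
Jahangoshahi and Lawler~\cite{JL} proved that $Z$ is smooth and estimated it
up to constants. We need several terms of its expansion.

\begin{lemma}\label{annulus}
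There are constants $c_0>0$ and $c_1$ such that, uniformly as $q\to0$,
\[
Z=c_0\,q^{2/3}(\sin\alpha\sin\alpha')^{3/4}
\bigl[1+3qY+q^{4/3}\re(c_1e^{2i\psi})+O(q^{5/3})\bigr].
\]
\end{lemma}

\begin{proof}
The annulus Loewner vector field~\cite{Zann} is
\[
H(z)=\cot\frac z2+4\sum_{n\ge1}\frac{q^{2n}\sin nz}{1-q^{2n}}
=\frac2z+\varrho\,z+O(z^3),\qquad\varrho=-\frac16+O(q^2).
\]
On the top, $H(x+ip)=-i+\tilde H(x)$, where
$\tilde H(x)=4\sum_{n\ge1}q^n(1-q^{2n})^{-1}\sin nx$.

Run half-plane \SLE\ from $x_1$ to $\infty$ for a short time, with Loewner
maps $\tilde g_t$ and driving function $U_t$. Let $g_t$ map the slit cylinder
onto a cylinder of height $p_t$. Evaluate $Z$ at the images of the tip and of
the other three points. Multiply by $(g_t\circ\tilde g_t^{-1})'(U_t)^h$, and
by $|g_t'|^h$ at those three points. By~\eqref{markov}, the product is the
density of the initial segment under the two-curve measure, so it is a local
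martingale. At time zero,
\[
\p_tg_t=H(\cdot-x_1),\qquad\p_t\tilde g_t=2/(\cdot-x_1),\qquad\p_tp_t=-1.
\]
Write $(z_1,\dots,z_4)=(x_1,x_2,y_1,y_2)$. It\^o's formula and symmetry give,
for each $j$,
\[
\p_pZ=\tfrac43\p_j^2Z+\sum_{k\ne j}
\bigl[H_{jk}(z_k-z_j)\p_k+hH_{jk}'(z_k-z_j)\bigr]Z+h\varrho Z,
\]
where $H_{jk}$ is $H$ for points on the same side and $\tilde H$ otherwise.

Average the four equations. The part of the operator of order $q^0$ is
\[
\sum_{\theta\in\{\alpha,\alpha'\}}\Bigl[\frac16\p_\theta^2
+\frac14\cot\theta\,\p_\theta-\frac5{32\sin^2\theta}\Bigr]
+\frac13\p_\psi^2-\frac5{48}.
\]
It has the eigenfunction $(\sin\alpha\sin\alpha')^{3/4}$, with eigenvalue
$-2/3$. The part of order $q$ is $q\,(\frac54Y-\sum_j\p_jY\,\p_j)$. After
conjugation by the eigenfunction, the term of this part without derivatives is
$2qY$.

Regard $\alpha,\alpha'$ as polar angles on two copies of the sphere $S^4$,
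whose Laplacians $\Delta_1,\Delta_2$ act as $\p^2+3\cot(\cdot)\,\p$. Put
\[
\mathcal L=\tfrac16(\Delta_1+\Delta_2)+\tfrac13\p_\psi^2,\qquad
Z=q^{2/3}(\sin\alpha\sin\alpha')^{3/4}e^{3qY}u.
\]
Since $\mathcal LY=-\frac53Y$, the potential of order $q$ in the equation for
$u$ is $(3-5+2)qY=0$. Thus
\begin{equation}\label{heat}
\p_pu=\mathcal Lu+O(q)\cdot\nabla u+O(q^2)\,u.
\end{equation}
The coefficients are bounded up to the poles. Indeed, the $\alpha$-component
of each correction to the drift is a difference of values of a smooth periodic
function at points $2\alpha$ apart, or an odd periodic function of $2\alpha$.
It therefore contains a factor $\sin\alpha$, and likewise for $\alpha'$.

Locally in $p$, $Z$ is bounded, as one sees by dropping disjointness. So
$u=O((\sin\alpha\sin\alpha')^{-3/4})$, and interior estimates show that $u$
and $\nabla u$ are square integrable on $S^4\times S^4\times S^1$. The poles
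have zero capacity. Hence $u$ is a weak solution of~\eqref{heat} on this whole
compact manifold. By parabolic regularity and the maximum principle, $u$ stays
between two positive constants for $p\ge1$, and its gradient is bounded.

The function $u$ is invariant under exchanging $x_1$ and $x_2$, which is
$(\alpha,\psi)\mapsto(\pi-\alpha,\psi+\pi)$, and likewise under exchanging
$y_1$ and $y_2$. On such functions the eigenvalues of $-\mathcal L$ are
\[
\frac{n(n+3)+n'(n'+3)}6+\frac{k^2}3,\qquad n\equiv n'\equiv k\pmod2.
\]
These are $0$ for constants, $4/3$ for $e^{\pm2i\psi}$, and at least $5/3$
otherwise. The last two terms of~\eqref{heat} are $O(q)$, so Duhamel's formula
gives $\nabla u=O(q)$. Those terms are therefore $O(q^2)$. A second use of the
formula gives $u=c_0[1+q^{4/3}\re(c_1e^{2i\psi})+O(q^{5/3})]$.
\end{proof}

Now take strands in $\ol B_r$, $r\ge2$, with core $\ol B_1$. Let $E_r$ be the
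event that there is exactly one strand $\eta$. Average its law over reversal
and the four rotations by multiples of $\pi/2$.

\begin{lemma}\label{strandlaw}
There is a measure $\pi_r$, independent of $D,a,b$, such that for $t\ge Cr$
the averaged law of $\eta$ on $E_r$ is
\[
t^{-2/3}\sin^2\alpha\,\bigl[1+O((r/t)^{5/3})\bigr]\,\pi_r(d\eta).
\]
\end{lemma}

\begin{proof}
Put $\varepsilon=r/t$ and $\hat\eta=\eta\cup\ol B_1$. Let
$f(z)=z+a_2z^2+\cdots$ map $D$ onto $B_t$. Let $g(z)=z+b_0+\cdots$ map the
exterior of $\hat\eta$ onto $\{|z|>\rho\}$, so that $\rho$ is comparable to
$r$. Let $\Phi$ map the region between $\hat\eta$ and $\p D$ onto
$\{q<|z|<1\}$.

By Lemma~\ref{factor}, the $\lambda$-density of $\eta$ on $E_r$ is the mass of
disjoint pairs of arms in this region, divided by $H_D(a,b)^h$. Use the charts
$\log f$ and $\log g$; the change of chart at $\eta^\pm$ gives a factor that
depends only on $\eta$. After averaging over reversal, the density is, up to
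such a factor,
\begin{equation}\label{density}
\sin^{5/4}\alpha\ \prod_{a,b}\Bigl|\frac{d\log\Phi}{d\log f}\Bigr|^h\,
\prod_{\eta^\pm}\Bigl|\frac{d\log\Phi}{d\log g}\Bigr|^h\ Z,
\end{equation}
where $Z$ is evaluated at the $\Phi$-images of the four points.

Call a quantity \emph{odd} if it is $O(\varepsilon)$ and its values for $\eta$
and $-\eta$ have sum $O(\varepsilon^2)$. The function
$v=\log|tz\Phi/(fg)|$ is harmonic and has zero flux. On $\p D$ it equals
$-\re(b_0/z)+O(\varepsilon^2)$. On $\p\hat\eta$ it equals
$\log(qt/\rho)-\re(a_2z)+O(\varepsilon^2)$. Let $v_1$ be the harmonic
extension of $-\re(b_0/z)$ to $D$, and let $v_2$ be the bounded harmonic
extension of $-\re(a_2z)$ to the exterior of $\hat\eta$. Each is
$O(\varepsilon)$, and each varies by $O(\varepsilon^2)$ on the other boundary
component. A harmonic function with zero flux on a round annulus has equal
means on the two circles. Hence
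\[
v=v_1+v_2-v_2(\infty)+O(\varepsilon^2).
\]

Replacing $\eta$ by $-\eta$ replaces $b_0,v_1(z),v_2(z)$ by
$-b_0,-v_1(z),-v_2(-z)$. So $\log|t\Phi/f|$ is odd on the collar
$\{|f|>t/2\}$. Similarly $\log|t\Phi/g|$ is odd on the collar $\{|g|<2\rho\}$,
when points there are rotated along with $\eta$. Each function is constant on
its boundary circle, so by reflection its derivatives there are odd too. It
follows that $\log(qt/\rho)$ is odd, as are the logarithms of the four
derivatives in~\eqref{density}. So are the changes in $\log\sin\alpha$ and
$\log\sin\alpha'$ when these angles are measured by $\Phi$ instead of $f$ and
$g$. The angle $\psi$ changes by $O(\varepsilon)$, because the Laurent series
of $v$ shows that its conjugate varies by $O(\varepsilon)$ between the
collars.

Measure all angles by $f$ and $g$. Lemma~\ref{annulus} turns~\eqref{density}
into
\[
c_0\Bigl(\frac\rho t\Bigr)^{2/3}\sin^2\alpha\,\sin^{3/4}\alpha'\,
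\Bigl[1+\text{odd}+\frac{3\rho}tY
+\Bigl(\frac\rho t\Bigr)^{4/3}\re(c_1e^{2i\psi})+O(\varepsilon^{5/3})\Bigr].
\]
Rotating $\eta$ by $\pi/2$ fixes $\rho$ and $\alpha'$ and shifts $\psi$ by
$\pi/2$. Averaging over the four rotations thus reduces the bracket to
$1+O(\varepsilon^{5/3})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{estimate}]
For bounded $t$ it suffices to use Lemma~\ref{product}(b), so let $t$ be
large. For $r=2,4,8,\dots$ the events $E_r$ increase; put $E_1=\emptyset$. On
$E_r$, the quantity $J\,1_{E_r\sm E_{r/2}}$ is a symmetric function $J_r$ of
the unoriented strand. If $J\ne0$ and $E_r$ fails, there are at least two
strands. So Lemmas~\ref{product} and~\ref{four} give
\begin{equation}\label{tail}
\E_D\bigl[|J|\,;\,E_r^c\bigr]\le C\|J\|\,r^{-5/2},\qquad t\ge Cr.
\end{equation}
Apply Lemma~\ref{strandlaw} and~\eqref{tail} in a disk of radius $Cr$ with
antipodal ends. This gives
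\[
\int|J_r|\,d\pi_r\le C\|J\|\,r^{2/3-5/2}=C\|J\|\,r^{-11/6}.
\]
Set $m(J)=\sum_r\int J_r\,d\pi_r$. For general $D$, use Lemma~\ref{strandlaw}
for $r\le t/C$ and~\eqref{tail} for the remainder. The error, including the
tail of the series for $m(J)$, is at most
\[
C\|J\|\Bigl[t^{-2/3}\sum_r r^{-11/6}(r/t)^{5/3}+t^{-5/2}\Bigr]
\le C\|J\|\,t^{-7/3}.\qedhere
\]
\end{proof}

\end{document}
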